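# Fix-Mahonian Calculus: the equidistribution problem is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** With each Turing machine we associate a permutation statistic "stat," which is an integral linear combination of bivincular patterns. If the machine never halts, an explicit bijection of $\mathfrak S_n$ carries (fix, exc, des, inv, stat) to (fix, exc, des, inv, maj). If it halts, "stat" is not even Mahonian. Hence no algorithm recognizes the Mahonian, or the fix-Mahonian, pattern statistics. The method also proves the conjecture of Garrabrant and Pak that Wilf-equivalence of finite sets of classical patterns is undecidable, and shows that equality of their growth rates is undecidable too.

## 1. Introduction

Two statistics, or two tuples of statistics, are *equidistributed* if they have the same distribution over the symmetric group $\mathfrak S_n$ for every $n$. We write "fix," "exc," "des" and "inv" for the numbers of fixed points, excedances, descents and inversions, and "maj" for the major index. A statistic is *Mahonian* (resp. *Eulerian*) if it is equidistributed with "maj" (resp. "des").

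Foata and Han [FoHa08] proved, by means of two transformations, that several new triplets are equidistributed with (fix, des, maj) or with (fix, exc, maj). Like the other theorems of this kind, theirs rest on constructions made to measure. We ask whether such constructions can be replaced by a general procedure, and show that they cannot. The statistics will be written down by means of patterns, as follows.

A *bivincular pattern* [BCDK10] is a triple $[\pi,X,Y]$, where $\pi\in\mathfrak S_k$ and $X,Y\subseteq\{0,1,\dots,k\}$. An *occurrence* of it in $\sigma\in\mathfrak S_n$ is a sequence of positions $i_1<\dots<i_k$ such that $\sigma(i_1)\cdots\sigma(i_k)$ is order-isomorphic to $\pi$ and
$$i_{x+1}=i_x+1\quad(x\in X),\qquad j_{y+1}=j_y+1\quad(y\in Y).\tag{1.1}$$
Here $j_1<\dots<j_k$ are the values $\sigma(i_1),\dots,\sigma(i_k)$ in increasing order, $i_0=j_0=0$ and $i_{k+1}=j_{k+1}=n+1$. The pattern is *vincular* if $Y=\emptyset$ and *classical* if $X=Y=\emptyset$. The symbol $[\pi,X,Y]$ also denotes the number of occurrences. A *pattern statistic* is a finite linear combination of such numbers with integral coefficients.

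*Example.* We have $\operatorname{inv}=[21,\emptyset,\emptyset]$, $\operatorname{des}=[21,\{1\},\emptyset]$ and
$$\operatorname{maj}=[132,\{2\},\emptyset]+[231,\{2\},\emptyset]+[321,\{2\},\emptyset]+[21,\{1\},\emptyset].$$
The number of descents of $\sigma^{-1}$ is $[21,\emptyset,\{1\}]$.

Throughout, $M$ is a Turing machine started on the blank tape.

**Theorem 1.1.** *From $M$ one can compute a pattern statistic "stat" and a transformation $\Theta$ of each $\mathfrak S_n$ into itself such that*
$$(\operatorname{fix},\operatorname{exc},\operatorname{des},\operatorname{inv},\operatorname{stat})\,\sigma=(\operatorname{fix},\operatorname{exc},\operatorname{des},\operatorname{inv},\operatorname{maj})\,\Theta(\sigma)\tag{1.2}$$
*for every $\sigma$. If $M$ does not halt, then $\Theta$ is a bijection for every $n$. If $M$ halts, then "stat" is not Mahonian.*

**Theorem 1.2.** *From $M$ one can compute a pattern statistic that is Eulerian if and only if $M$ does not halt, and another one that is equidistributed with "fix" if and only if $M$ does not halt.*

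When both statistics are allowed to vary, adjacency of values is no longer needed.

**Theorem 1.3.** *From $M$ one can compute two sums of vincular patterns that are equidistributed if and only if $M$ does not halt.*

When only avoidance is counted, no adjacency is needed at all. For a set $E$ of classical patterns let $\operatorname{Av}_n(E)$ be the set of all $\sigma\in\mathfrak S_n$ in which no member of $E$ occurs. Two sets $E_0,E_1$ are *Wilf-equivalent* if $\#\operatorname{Av}_n(E_0)=\#\operatorname{Av}_n(E_1)$ for every $n$. The *growth rate* of $E$ is $\lim(\#\operatorname{Av}_n(E))^{1/n}$, when that limit exists.

**Theorem 1.4.** *From $M$ one can compute two finite sets $E_0,E_1$ of classical patterns, both having a growth rate, with the following properties. If $M$ does not halt, they are Wilf-equivalent. If $M$ halts, their growth rates are different.*

As the halting problem is undecidable, we obtain the following corollary.

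**Corollary 1.5.** *There is no algorithm for any of the following questions.*

1. *Is a given pattern statistic Mahonian? Is it Eulerian? Is it equidistributed with "fix"?*
2. *For a given pattern statistic "stat," is (fix, des, stat) equidistributed with (fix, des, maj)? Is (fix, exc, stat) equidistributed with (fix, exc, maj)?*
3. *Are two given sums of vincular patterns equidistributed?*
4. *Are two given finite sets of classical patterns Wilf-equivalent? Do they have the same growth rate?*

In particular, the least $n$ at which a pattern statistic fails to be Mahonian has no computable bound. We may also let $M$ search for a contradiction in ZFC. If ZFC is consistent, Gödel's second theorem then provides a Mahonian pattern statistic, and a Wilf-equivalence, that cannot be proved to be such in ZFC.

The distributions of the two triplets in question 2 are known from Gessel and Reutenauer [GeRe93] and from Shareshian and Wachs [ShWa10]. The classification of Mahonian statistics by patterns was begun by Babson and Steingrímsson [BaSt00], for vincular patterns of length at most three. Foata and Zeilberger [FoZe01] confirmed four of their candidates, partly by computer.

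The closest earlier work is that of Garrabrant and Pak [GaPa16]. They proved that it is undecidable whether $\#\operatorname{Av}_n(E_0)\equiv\#\operatorname{Av}_n(E_1)\pmod 2$ for all $n$, and conjectured the same for equality. To our knowledge that conjecture has remained open. We take from their paper the idea of simulating a machine by patterns, and the use of simple permutations as an alphabet.

The difficulty is that nearly all permutations encode no computation, and their contributions must cancel exactly, not only modulo 2. To that end we attach a binary *spin* to each step of a computation. The spins can be changed bijectively unless an unbroken sequence of correct steps joins the start to the halt. This device is the switching of signed graphs, which goes back to Harary [Ha53].

In Section 2 the machine is replaced by a recurrence. The transformation $\Theta$ is constructed in Section 3, and Theorems 1.1–1.3 are verified in Section 4. Theorem 1.4 is proved in Sections 5 and 6, which do not depend on Sections 3 and 4. We do not know whether question 1 remains undecidable for vincular patterns alone, or question 4 for single patterns.

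## 2. The sequence $(x_j)$

**Lemma 2.1.** *From $M$ one can compute a finite set $A$, a letter $\alpha\in A$, a subset $\Omega\subseteq A\setminus\{\alpha\}$ and maps $F:A^2\to A$, $\operatorname{par}:A\to\{0,1\}$ with the following property. The sequence*
$$x_1=\alpha,\qquad x_{j+1}=F(x_j,\,x_{\lceil j/2\rceil})\quad(j\ge1)\tag{2.1}$$
*satisfies $\operatorname{par}x_j\equiv j\pmod 2$, and it meets $\Omega$ if and only if $M$ halts.*

*Proof.* We first make the standard passage from $M$ to a triangle of Pascal type. Write each configuration of $M$ as a two-way infinite word over a finite alphabet $T$, the scanned cell also carrying the state. The initial word has a single letter $t_0$ different from the blank $\square$. Each letter of the next word is obtained from the three letters above it by a map $H:T^3\to T$.

Let $Q:=T\sqcup T^2$ and define $G:Q^2\to Q$ by
$$G(a,b):=(a,b),\qquad G((a,b),(b',c)):=H(a,b,c)\qquad(a,b,b',c\in T).$$
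When only one argument is a pair, the other one is read as $(\square,\square)$. Row 1 of the triangle is $t_0$. If row $k$ is $c_1\cdots c_k$, then row $k+1$ is
$$G(\square,c_1)\;G(c_1,c_2)\cdots G(c_{k-1},c_k)\;G(c_k,\square).$$
By induction, row $2t+1$ shows the cells $-t,\dots,t$ at time $t$.

Now let $A$ consist of the triples $(y,m,\varepsilon)$, where $y\in Q\sqcup\{\bullet,\#,*\}$, $m\in Q$ and $\varepsilon\in\{0,1\}$. Put $\operatorname{par}(y,m,\varepsilon):=\varepsilon$ and $\alpha:=(*,\square,1)$. Let $\Omega$ consist of the triples whose first component is a letter of $T$ carrying the halting state. If the first argument of $F$ ends with $(m,\varepsilon)$ and the second one begins with $y$, the value of $F$ is given by the following table.

| | $y\in Q$ | $y=\bullet$ | $y=\#$ | $y=*$ |
|---|---|---|---|---|
| $\varepsilon=1$ | $(G(m,y),y,0)$ | $(\bullet,m,0)$ | $(G(m,\square),\square,0)$ | $(t_0,\square,0)$ |
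| $\varepsilon=0$ | $(\bullet,m,1)$ | $(\bullet,m,1)$ | $(\#,m,1)$ | $(\#,m,1)$ |

We claim that the first components of the block $x_{2^k},\dots,x_{2^{k+1}-1}$ spell row $k$ followed by $\#$, once the symbols $\bullet$ are deleted, and that the block ends with $(\#,\square,1)$. For $k=1$ the block is $(t_0,\square,0),(\#,\square,1)$.

In general, $x_{2i}$ and $x_{2i+1}$ are produced while $x_i$ is read. While a block is being read, the second component holds the last letter of $Q$ met in that block, or $\square$ if there has been none. So the table turns row $k$ into row $k+1$. This proves the claim and the lemma. ∎

Those data are fixed from now on.

## 3. The transformation $\Theta$

Identify $A$ with $\{1,\dots,r\}$. For $x\in A$ let $\lambda_x\in\mathfrak S_{r+1}$ be the transposition of $x$ and $x+1$. Put
$$\tau_0:=213,\qquad\tau_1:=132,\qquad d:=r+11.$$
The direct sum $\pi\oplus\pi'$ is the word $\pi$ followed by the word $\pi'$, the letters of the latter being increased by the length of $\pi$.

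A *window* of $\sigma$, with *label* $x\in A$ and *spin* $s\in\{0,1\}$, is a factor of $d$ consecutive letters that is order-isomorphic to
$$4321\oplus\tau_s\oplus\lambda_x\oplus123.\tag{3.1}$$
For a window $u$ we denote the label by $x(u)$ and the spin by $s(u)$, and use the following terms.

- The letters that form $\tau_s$ make up the *core*. The window is *tight* if they are consecutive integers.
- The last three letters are written $b(u)<a(u)<a'(u)$. We call $a(u)$ and $a'(u)$ the *addresses* of $u$.
- The window is *initial* if it begins at position 1, and *final* if it ends at position $n$.
- A window $v$ *follows* $u$ if it begins just after the end of $u$.
- To *flip* $u$ is to rearrange its core so that $\tau_s$ becomes $\tau_{1-s}$.

**Lemma 3.1.** *Two distinct windows have at most one letter in common. A flip changes the spin of one window. It does not change the places, labels, tightness or last three letters of any window, nor the other spins.*

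*Proof.* Encode the descents and rises of (3.1) as a word in $\mathsf D$ and $\mathsf U$. That word begins with $\mathsf{DDD}$, contains no other factor $\mathsf{DDD}$, and ends with $\mathsf U$. If two windows shared two letters, a nonempty proper right factor of one such word would be a left factor of another. It would end with $\mathsf U$, hence begin with $\mathsf{DDD}$, which is impossible.

A flipped window is still a window, and the core contains neither of its end letters. Therefore no other window meets that core, either before or after the flip. ∎

An address $e$ of a window $w$ has up to two *neighbors* $e^-$ and $e^+$.

- If $e=a(w)$, then $e^+:=a'(w)$. Also $e^-:=0$ if $w$ is initial, and $e^-:=a'(w')$ if $w$ follows a window $w'$.
- If $e=a'(w)$, then $e^-:=a(w)$. Also $e^+:=a(w')$ if a window $w'$ follows $w$.

Suppose that $v$ follows $u$. A *certificate* for $(u,v)$ is an address $e$ of a window $w$, having both neighbors, such that
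$$x(v)=F(x(u),x(w)),\qquad a'(u)<a(v),\qquad e^-<b(u)<e<b(v)<e^+.\tag{3.2}$$
It is *strict* if $e=b(u)+1$. Thus each pair has at most one strict certificate. By Lemma 3.1, certificates are unaffected by flips.

A *chain* is a sequence of windows $u_1,\dots,u_k$ such that $u_1$ is initial with label $\alpha$, $u_k$ is final, each $u_{j+1}$ follows $u_j$, and each pair $(u_j,u_{j+1})$ has a certificate.

**Lemma 3.2.** *In every chain we have $x(u_j)=x_j$ for all $j$. Conversely, for each $k$ some permutation of order $kd$ has a chain whose windows are all tight and whose pairs all have strict certificates.*

*Proof.* The windows of a chain cover $\sigma$, so by Lemma 3.1 there are no other windows. Let $e_1,\dots,e_{2k}$ be their addresses from left to right, let $e_0:=0$, and write $b_j:=b(u_j)$. By (3.2) the sequence $(e_i)$ is increasing. If $e_{m_j}$ is a certificate for $(u_j,u_{j+1})$, then
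$$e_{m_j-1}<b_j<e_{m_j}<b_{j+1}<e_{m_j+1}.$$
As $b_1<e_1$, we get $m_1=1$. Locating $b_{j+1}$ in two ways gives $m_{j+1}=m_j+1$. Hence $m_j=j$. Since $e_j$ lies in $u_{\lceil j/2\rceil}$, the labels obey (2.1).

For the converse, juxtapose $k$ factors of length $d$. Fill the first $d-3$ places of the $j$-th factor with the integers $(j-1)(d-3)+1,\dots,j(d-3)$, arranged as $4321\oplus\tau_0\oplus\lambda_{x_j}$. Fill its last three places with $b_j,e_{2j-1},e_{2j}$, where the $3k$ largest values are named in the order
$$b_1<e_1<b_2<e_2<\dots<b_k<e_k<e_{k+1}<\dots<e_{2k}.$$
Each factor is then a tight window, and $e_j$ is a strict certificate for the $j$-th pair. ∎

Draw an *arc* $u\to v$ between two tight windows in each of the following cases:

(1) $v$ follows $u$, and $(u,v)$ has a strict certificate;

(2) $u$ is final with $x(u)\in\Omega$, and $v$ is initial with $x(v)=\alpha$.

At most one arc enters, and at most one arc leaves, each window. The arcs are unaffected by flips.

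The permutation $\Theta(\sigma)$ is derived from $\sigma$ by flipping, simultaneously, every window $v$ that receives an arc from a window of spin 1. Finally, define
$$\operatorname{stat}\sigma:=\operatorname{maj}\sigma+\sum_{u\to v}s(u)\,\bigl(1-2s(v)\bigr).\tag{3.3}$$

*Example.* Take $A=\{1,2\}$, $\alpha=1$, $\Omega=\{2\}$ and $F$ identically equal to 2. Then $d=13$, and the permutation of Lemma 3.2 for $k=2$ is

4 3 2 1 **6 5 7** 9 8 10 21 22 24 | 14 13 12 11 **16 15 17** 18 20 19 23 25 26,

the cores being in boldface. The address 22 is a strict certificate, and the two arcs form a cycle. Flipping the cores gives four permutations, on which "maj" and "stat" have different distributions:

| spins | 0, 0 | 0, 1 | 1, 0 | 1, 1 |
|---|---|---|---|---|
| maj | 117 | 118 | 118 | 119 |
| stat | 117 | 119 | 119 | 117 |

## 4. Verification of Theorems 1.1–1.3

A *configuration* is a finite list of requirements on positions $i_1,\dots,i_m$ (not necessarily distinct), each of one of the forms
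$$i_g<i_h,\quad\sigma(i_g)<\sigma(i_h),\quad i_h=i_g+1,\quad i_g=1,\quad i_g=n,\quad\sigma(i_h)=\sigma(i_g)+1.$$

**Lemma 4.1.** *The number of $m$-tuples satisfying a configuration is a sum of bivincular patterns, which can be computed from the configuration. Those patterns are vincular if the last form does not occur.*

*Proof.* Sort the tuples according to the equalities and the order among their positions, and to the order among their values. For each of the finitely many types, the requirements either cannot be met or reduce to conditions of the form (1.1). ∎

Consider the triples $(u,v,e)$, where $v$ follows $u$, the two spins are prescribed, and $e$ is a certificate for $(u,v)$. Such a triple determines the positions of $u$, $v$, $w$, and of $w'$ when that window is needed. Separate the three cases for the neighbors of $e$, and the possible labels and spins. The number of triples then becomes a finite sum of numbers as in Lemma 4.1, with no requirement of the last form.

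Tightness and strictness only add requirements of the last form. Since a strict certificate is unique, the number of arcs of type (1) with prescribed spins is a pattern statistic. The same is clear for type (2). Hence "stat" is a pattern statistic, computable from $M$.

*Proof of Theorem 1.1.* Flip a tight window of spin 0. Its core is preceded by a smaller letter and followed by a greater one. So the only change in the descent set is that one descent moves one step to the right. Thus "des" is preserved and "maj" increases by 1. The statistic "inv" is preserved, because $213$ and $132$ both have one inversion.

Let the core occupy the positions $i+1,i+2,i+3$ and have the values $j+1,j+2,j+3$. The differences $\sigma(p)-p$ on the core are $j-i+\tau_s(t)-t$ for $t=1,2,3$. They form the multiset $\{j-i-1,\,j-i,\,j-i+1\}$ for both spins. Therefore "fix" and "exc" are preserved.

If $u\to v$, the spin of $v$ in $\Theta(\sigma)$ is $s(u)+s(v)$ modulo 2, that is, $s(v)+s(u)(1-2s(v))$. The other spins do not change. Comparison with (3.3) gives (1.2).

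Now split $\mathfrak S_n$ into orbits under the flips of tight windows. All permutations of an orbit have the same arcs, and $\Theta$ maps each orbit into itself. If the arcs form no cycle, they form disjoint paths. The old spins are then recovered from the new ones by starting at the origin of each path. So $\Theta$ is a bijection of that orbit.

Suppose that the arcs form a cycle. As the arcs of type (1) go from left to right, the cycle uses the arc of type (2). Its windows therefore form a chain of length $k=n/d$, whose last label is in $\Omega$. By Lemmas 3.2 and 2.1 the machine halts. Consequently, $\Theta$ is a bijection for every $n$ when $M$ does not halt.

On an orbit $O$ with a cycle, let $c(O)$ be the major index of the permutation whose spins are all 0. The generating polynomial for "maj" over $O$ is $q^{c(O)}(1+q)^k$. The map $\Theta$ takes each spin vector of even weight twice as a value, and takes no other value. So the generating polynomial for "stat" over $O$ is $q^{c(O)}\bigl((1+q)^k+(1-q)^k\bigr)$. Hence, for $n=kd$,
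$$\sum_{\sigma\in\mathfrak S_n}q^{\operatorname{stat}\sigma}-\sum_{\sigma\in\mathfrak S_n}q^{\operatorname{maj}\sigma}=(1-q)^k\sum_Oq^{c(O)},\tag{4.1}$$
where $O$ runs over the orbits with a cycle. If $M$ halts, choose $k$ with $x_k\in\Omega$. By Lemma 3.2 such an orbit exists, and the right-hand side is not zero. ∎

*Proof of Theorem 1.2.* Lemmas 3.1 and 3.2 hold for any two distinct cores $\tau_0,\tau_1$ of equal length without three consecutive descents, $d$ being adjusted accordingly. The proofs of the bijectivity of $\Theta$ and of (4.1) use only one property of "maj": it is a pattern statistic that increases by 1 when a tight window is flipped from spin 0 to spin 1.

The statistic "des" has that property for $\tau_0=2413$, $\tau_1=3142$. This gives the first assertion.

For the second one, put $\sigma(0):=0$ and let $\operatorname{suc}\sigma$ be the number of $i\in\{1,\dots,n\}$ with $\sigma(i)=\sigma(i-1)+1$. Thus
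$$\operatorname{suc}=[12,\{1\},\{1\}]+[1,\{0\},\{0\}].$$
Exactly $(n-\#I)!$ permutations satisfy this equality for all $i$ in a given set $I$, and just as many fix $I$ pointwise. By inclusion–exclusion, "suc" is equidistributed with "fix."

Take $\tau_0=321$ and $\tau_1=231$. Neither core begins with its least letter or ends with its greatest one, so no succession crosses the boundary of a core. Inside a tight core there are 0 and 1 successions, respectively. So "suc" has the required property. ∎

*Proof of Theorem 1.3.* Return to the cores $213$ and $132$, and allow all windows to be flipped, tight or not. Let $J(u,v)$ be the number of certificates for $(u,v)$, and let $S(\sigma)$ be the sum of the $J(u,v)$ over all pairs such that $v$ follows $u$ and $s(u)\ne s(v)$.

Call $\sigma$ *framed* if it has an initial window $u_1$ with label $\alpha$ and a final window $z$ with label in $\Omega$. Define
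$$f:=S+\chi\bigl(\sigma\text{ is framed and }s(u_1)\ne s(z)\bigr),$$
$$g:=S+\chi\bigl(\sigma\text{ is framed and }s(u_1)=s(z)\bigr),$$
where $\chi$ is 1 or 0 according as its argument is true or false. By Lemma 4.1 and the discussion following it, both are sums of vincular patterns. They agree on the permutations that are not framed.

Let $\sigma$ be framed but have no chain. Form the longest sequence $u_1,u_2,\dots,u_l$ in which each $u_{j+1}$ follows $u_j$ and $J(u_j,u_{j+1})>0$. It does not contain $z$. Flipping all its windows is an involution that preserves $S$ and exchanges $f$ and $g$.

There remain the framed permutations having a chain. By Lemmas 3.2 and 2.1 they exist if and only if $M$ halts. On them $g$ never vanishes, since $S=0$ forces all the spins to be equal. On the other hand, $f$ vanishes when all the spins are 0. So, if they exist in $\mathfrak S_n$, the statistic $f$ has more zeros there than $g$. ∎

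## 5. The colored permutations

A permutation $\sigma$ is now regarded as the set of points $(i,\sigma(i))$. It is *indecomposable* if it is not a direct sum of two nonempty permutations. Equivalently, the graph whose edges are its inversions is connected. The connected components of that graph are the indecomposable summands of $\sigma$.

In a *colored permutation* each point is either *neutral* or bears one color from the set
$$\Gamma:=\{L_{x,s}:x\in A,\ s\in\{0,1\}\}\cup\{R,N,P\}.$$
An occurrence of a colored pattern has to respect the colors.

A *cell* $u$ is a pair of points, the first of color $L_{x,s}$, the second of color $R$, the first being to the left of and above the second. Its label is $x(u):=x$ and its spin is $s(u):=s$. Its *column* (resp. *row*) is the open vertical (resp. horizontal) strip between its two points.

Write $u\xrightarrow{N}v$ if some point of color $N$ lies in the column of $u$ and in the row of $v$. Define $u\xrightarrow{P}v$ likewise. A cell $u$ is a *starting cell* if $x(u)=\alpha$ and $u\xrightarrow{P}u$. It is a *halting cell* if $x(u)\in\Omega$.

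There is a *link* from $u$ to $v$ if $u$ is not halting and there are cells $w,w'$ such that
$$u\xrightarrow{N}v,\qquad u\xrightarrow{P}w,\qquad v\xrightarrow{P}w',\qquad x(v)=F(x(u),x(w)),\tag{5.1}$$
with $w'=w$ if $\operatorname{par}x(u)=1$, and $w\xrightarrow{N}w'$ if $\operatorname{par}x(u)=0$.

For $\eta\in\{0,1\}$ consider the following rules.

(R1) Of two distinct cells, one lies entirely to the left of and below the other.

(R2) The column of a cell contains at most one point of color $N$ and at most one of color $P$.

(R3) Linked cells have the same spin.

(R4) Every starting cell has spin 0.

(R5)$_\eta$ Every halting cell has spin $\eta$.

**Lemma 5.1.** *One can compute a finite set $V_\eta$ of indecomposable colored patterns, without neutral points, such that a colored permutation obeys the five rules if and only if it avoids $V_\eta$.*

*Proof.* Each violation is exhibited by at most twelve colored points, and it persists when points are added. Those points form a connected set in the inversion graph, for the following reasons. A cell is an inversion. A point in the column or in the row of a cell forms an inversion with one of the two points of that cell. Two disjoint cells with no inversion between them are placed as (R1) requires.

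We may then take for $V_\eta$ the set of all indecomposable colored permutations of length at most twelve, without neutral points, that violate a rule. ∎

A *shape* is a class of colored permutations obeying (R1) and (R2) and differing only by the spins of their cells. The members of a shape have the same underlying permutation, the same neutral points and the same links. By (R1) distinct cells are disjoint, so the spins can be chosen independently. Let $\nu_\eta(Z)$ be the number of members of the shape $Z$ that obey (R3), (R4) and (R5)$_\eta$.

**Proposition 5.2.** *For every shape $Z$ we have $\nu_0(Z)\ge\nu_1(Z)$, with equality if $M$ does not halt. If $M$ halts, there is an indecomposable shape with $\nu_0(Z)>\nu_1(Z)$ whose underlying permutation avoids $654321$. It can be given any number of neutral points, the other points being unchanged.*

*Proof.* By (R3) the spin is constant on each connected component of the graph of links. Hence $\nu_\eta(Z)$ is a product over those components, with the following factors.

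| The component contains | $\eta=0$ | $\eta=1$ |
|---|---|---|
| no starting cell and no halting cell | 2 | 2 |
| cells of just one of those two kinds | 1 | 1 |
| cells of both kinds | 1 | 0 |

Thus $\nu_0(Z)\ge\nu_1(Z)$, and the inequality is strict exactly when some component contains cells of both kinds.

Consider such a component. By (R1) and (R2) the relations $\xrightarrow{N}$ and $\xrightarrow{P}$ are partial functions, denoted by $N$ and $P$. So at most one link leaves each cell, and none leaves a halting cell. The component is therefore a tree directed towards its halting cell. Let $u_1,u_2,\dots,u_k$ be the path from a starting cell to that root. We claim that
$$x(u_j)=x_j,\qquad P(u_j)=u_{\lceil j/2\rceil}.$$
This is true for $j=1$. If it is true up to $j$, then $w=u_{\lceil j/2\rceil}$ in (5.1), so that $x(u_{j+1})=x_{j+1}$. Moreover $P(u_{j+1})=w$ when $j$ is odd, and $P(u_{j+1})=N(u_{j/2})=u_{j/2+1}$ when $j$ is even. This proves the claim. Hence $x_k\in\Omega$, and $M$ halts.

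Conversely, let $k$ be least with $x_k\in\Omega$. Take the colored permutation formed by the following points of the plane:

- $(j,\ j+0.9)$ of color $L_{x_j,0}$, and $(j+0.9,\ j)$ of color $R$, for $1\le j\le k$;
- $(j+0.1,\ j+1.1)$ of color $N$, for $1\le j<k$;
- $(j+0.2,\ j/2+0.7)$ of color $P$, for $1\le j\le k$;
- any number of neutral points $(t,t)$ with $1.3<t<1.6$.

It has $k$ cells $u_1,\dots,u_k$ and obeys (R1) and (R2). We have $N(u_j)=u_{j+1}$ for $j<k$, and $P(u_j)=u_{\lceil j/2\rceil}$. So links join the starting cell $u_1$ to the halting cell $u_k$.

The points of color $N$ connect consecutive cells in the inversion graph, and every remaining point outside the cells lies in a column. Hence the permutation is indecomposable. Being a union of five increasing sequences, it avoids $654321$. ∎

## 6. The sets $E_0$ and $E_1$

We first remove the colors. An *interval* of a permutation is a set of points whose positions, and whose values, are consecutive integers. A permutation is *simple* if its only nonempty intervals are the single points and the whole set. Simple permutations of length at least 4 are indecomposable.

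The number of simple permutations of length $h$ is asymptotic to $h!/e^2$ [AAK03]. At most $25^h$ permutations of that length avoid $654321$, as each of them is a union of five increasing sequences. By exhaustive search we can therefore find distinct simple permutations $\gamma_c$ $(c\in\Gamma)$, of a common length $h$, each containing $654321$.

For a colored permutation $\rho$ let $\iota(\rho)$ be the permutation obtained by replacing each point of color $c$ by an interval order-isomorphic to $\gamma_c$. The neutral points remain single points. The sets that replace the points of $\rho$ are called *blocks*. Note that $\iota(\rho)$ is indecomposable if and only if $\rho$ is.

Let $\mathcal T$ be the set of all colored permutations whose underlying permutation avoids every $\gamma_c$. Let $B$ be the set of all permutations of length $h+1$ having an occurrence of some $\gamma_c$ that is not an interval. The members of $B$ are indecomposable. A permutation avoids $B$ if and only if all its occurrences of the $\gamma_c$ are intervals.

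**Lemma 6.1.** *The map $\iota$ is a bijection of $\mathcal T$ onto the set of permutations avoiding $B$. If $\rho\in\mathcal T$ and $\pi$ is a colored pattern without neutral points, then $\rho$ contains $\pi$ if and only if $\iota(\rho)$ contains $\iota(\pi)$.*

*Proof.* An occurrence of $\gamma_c$ in $\iota(\rho)$ meets each block in an interval of that occurrence. As $\gamma_c$ is simple, the occurrence either is a block or meets each block at most once. The second case is excluded when $\rho\in\mathcal T$. So the occurrences of $\gamma_c$ in $\iota(\rho)$ are exactly the blocks of color $c$. It follows that $\iota(\rho)$ avoids $B$, that it determines $\rho$, and that the assertion on $\pi$ holds.

Conversely, let $\sigma$ avoid $B$. Suppose that two distinct occurrences $I,I'$ of patterns $\gamma_c,\gamma_{c'}$ meet. They are intervals of the same size, so $I\cap I'$ and $I\setminus I'$ are nonempty intervals that partition $I$. This contradicts simplicity.

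The occurrences are thus disjoint intervals, and contracting them gives $\rho$ with $\iota(\rho)=\sigma$. If the underlying permutation of $\rho$ contained some $\gamma_c$, we could choose one point in each corresponding block. That would be an occurrence in $\sigma$ different from all the contracted ones. Hence $\rho\in\mathcal T$. ∎

Let $B_\eta:=B\cup\iota(V_\eta)$. It is a finite set of indecomposable classical patterns. Denote by $c_\eta(n)$ the number of indecomposable members of $\operatorname{Av}_n(B_\eta)$.

Membership of $\rho$ in $\mathcal T$, its indecomposability and the length of $\iota(\rho)$ depend only on the shape of $\rho$. By Lemmas 5.1 and 6.1 we then have
$$c_\eta(n)=\sum_Z\nu_\eta(Z),$$
where $Z$ runs over the indecomposable shapes contained in $\mathcal T$ whose images under $\iota$ have length $n$. The range of summation does not depend on $\eta$. Furthermore, a shape avoiding $654321$ is contained in $\mathcal T$. Proposition 5.2 now gives
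$$\begin{cases}c_0(n)=c_1(n)\text{ for all }n,&\text{if }M\text{ does not halt;}\\[2pt] c_0(n)\ge c_1(n)\text{ for all }n,\text{ strictly for all large }n,&\text{if }M\text{ halts.}\end{cases}\tag{6.1}$$

The sets $B_0$ and $B_1$ are therefore Wilf-equivalent if and only if $M$ does not halt. One more step separates the growth rates.

*Proof of Theorem 1.4.* By the theorem of Marcus and Tardos [MaTa04], at most $K^n$ permutations of order $n$ avoid a given pattern, where $K$ is an explicit function of the length of that pattern. Applied to a member of $B$, it gives a computable $K$ with $c_\eta(n)\le K^n$. Choose an integer $m$, not less than the length of any member of $B_0\cup B_1$, such that
$$(m-1)!>(2K)^m.$$
Let $E_\eta$ be the set of all indecomposable permutations of length $m+1$ that contain a member of $B_\eta$.

A permutation avoids $E_\eta$ if and only if each of its indecomposable summands either has length at most $m$ or avoids $B_\eta$. Indeed, an occurrence of a member of $E_\eta$ lies within one summand. Conversely, in a summand of length greater than $m$, an occurrence of a member of $B_\eta$ is a connected set of the inversion graph. It can be enlarged, one point at a time, to a connected set of $m+1$ points.

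Let $p(n)$ be the number of all indecomposable permutations of length $n$. Then
$$\sum_{n\ge0}\#\operatorname{Av}_n(E_\eta)\,z^n=\frac1{1-I_\eta(z)},\qquad I_\eta(z):=\sum_{n=1}^{m}p(n)z^n+\sum_{n>m}c_\eta(n)z^n.\tag{6.2}$$
If $M$ does not halt, then $I_0=I_1$ by (6.1), and the two sets are Wilf-equivalent.

In all cases $I_\eta$ converges for $|z|<1/K$. Every permutation of order $m$ beginning with $m$ is indecomposable, so $p(m)\ge(m-1)!$ and $I_\eta(1/(2K))>1$. Hence there is a unique $z_\eta$ in the interval $(0,1/(2K))$ with $I_\eta(z_\eta)=1$. It is the radius of convergence of the series on the left of (6.2).

The permutations avoiding $E_\eta$ are closed under direct sum, so their numbers are supermultiplicative. By Fekete's lemma the growth rate exists, and it equals $1/z_\eta$. If $M$ halts, (6.1) shows that $I_0(z)>I_1(z)$ for $0<z<1/K$. Therefore $z_0<z_1$, and the growth rates differ. ∎
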